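# On vector bundles on toric threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use piecewise linear support functions to construct rank two vector bundles on an arbitrary toric threefold. We deduce that every toric threefold has the resolution property, which answers a question of Totaro and Payne for these varieties. The construction extends to all separated threefolds with klt singularities in characteristic zero. We then use winding numbers to show that the equivariant statement is false: there is a complete toric threefold on which every toric vector bundle, of any rank, is trivial.

**Contents.** 1. Introduction. 2. Support functions and cohomology. 3. Rank two bundles and resolutions. 4. An inequality for Chern classes. 5. A threefold without toric vector bundles.

## 1. Introduction

A scheme has the *resolution property* if each of its coherent sheaves is a quotient of a vector bundle. This holds for quasi-projective and for $\mathbb Q$-factorial varieties, where sums of line bundles suffice. A complete singular variety may have no nontrivial line bundles, and Totaro [To] asked whether it still has the resolution property. The answer is yes for normal surfaces, by Schröer and Vezzosi [SV], and for all separated surfaces, by P. Gross [Gr]. Mathur and Schröer [MS] proved that every variety has the property outside a closed subset of codimension at least three.

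In dimension three the question has remained open even for toric varieties. Totaro singled out Fulton's toric threefold with trivial Picard group as an unknown case. Payne [Pa] found complete toric threefolds with no nontrivial toric vector bundles of rank at most three, and asked whether they have the resolution property. Later Perling and Schröer [PS] showed that every complete toric threefold carries nontrivial bundles of rank three.

We settle both the ordinary and the equivariant problem for toric threefolds, and the answers are opposite.

* Every toric threefold, over any field, has the resolution property (Theorem 3.5).
* So does every separated threefold with klt singularities over an algebraically closed field of characteristic zero (Theorem 3.6).
* There is a complete complex toric threefold on which every toric vector bundle is trivial (Theorem 5.3).

### 1.1. Support functions

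Two of our computations parallel those of M. Gross and Matessi [GM, §7.1]. In order to compare Lagrangian spheres with sheaves, they consider support functions on a toric surface which need not be convex. They compute cohomology in two ways: from the sectors on which the function is negative, and from the winding numbers of the polygon traced by its slopes. Negative winding accounts exactly for $H^1$. We apply a classical form of the first description to prove a vanishing of $H^2$ on threefolds, and of the second to compute a self-intersection number. Both are recalled in Section 2.

### 1.2. Rank two bundles

Let $\sigma$ be a maximal cone of a complete fan, and take a convex function which vanishes exactly on $\sigma$. Its values on the rays define a Weil divisor $D$, which in general is not $\mathbb Q$-Cartier. Convexity implies that $H^2(\mathcal O(2D))=0$.

Near each fixed point, after passing to a multiple, $\mathcal O(-D)$ is generated by two sections away from the point itself. This gives a local extension of $\mathcal O(-D)$ by $\mathcal O(D)$ whose middle term is free. The vanishing allows us to glue these extensions. The result is a rank two bundle with a map to $\mathcal O$ that is surjective exactly on the affine chart of $\sigma$. Tensor powers of these bundles generate all coherent sheaves.

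The idea of gluing local extensions by killing an obstruction in $H^2$ is used for surfaces in [SV] and [Gr]. Our local step is special to dimension three, and we make no claim in higher dimensions.

### 1.3. Toric vector bundles

The bundles just described need not be equivariant. Whether a complete toric variety always has a nontrivial *toric* bundle is a separate question, studied in [Pa], [GK] and recently [Cr]. In Section 4 we find fans for which every nontrivial vector bundle satisfies $\operatorname{ch}_2\cdot A<0$, with $A$ a fixed polarization of a resolution. In Section 5 we construct such a fan, with twelve rays, on which every piecewise quadratic function is a polynomial. This forces $\operatorname{ch}_2=0$ for toric bundles.

In the introduction of [Pa], nontrivial toric bundles are deduced from the resolution property, using the surjectivity of $K^0_T(X)\to K^0(X)$. That surjectivity can fail for singular toric threefolds [AGP], and our example shows that the implication fails too. A related failure for Chow cohomology was found by Katz and Payne [KP].

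## 2. Support functions and cohomology

Let $N\cong\mathbb Z^3$, with dual lattice $M$ and torus $T$. A fan $\Sigma$ in $N_{\mathbb R}$ defines a normal toric variety $X$ over a field $k$, with affine charts $U_\sigma$. An integer-valued function $\psi$ on the primitive generators $v$ of the rays defines the Weil divisor
$$D_\psi=\sum_v\psi(v)D_v .$$
When $\Sigma$ is complete and simplicial, we extend $\psi$ linearly on cones and allow real values. Then $N^1(X)_{\mathbb R}$ is the space of these *support functions* modulo linear functions. As in [GM], nef classes correspond to convex functions.

### 2.1. Negative sets

Fix $m\in M$. Call a generator $v$ *negative* if $\langle m,v\rangle+\psi(v)<0$. For $\tau\in\Sigma$, let $\tau_m$ be the cone spanned by the negative generators of $\tau$. Let $V(m)$ be the intersection of $\bigcup_\tau\tau_m$ with the unit sphere $S^2$. Demazure's formula [CLS, Theorem 9.1.3] reads
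$$H^i(X,\mathcal O(D_\psi))=\bigoplus_{m\in M}\widetilde H^{i-1}(V(m);k).\tag{2.1}$$
It holds over any field. Indeed, in degree $m$ the Čech complex of the maximal charts is the cochain complex of a simplex relative to the nerve of the covering of $V(m)$ by the sets $\sigma_m\cap S^2$.

**Proposition 2.1.** *Let $\Sigma$ be complete. If $\psi$ is the restriction to the generators of a convex, positively homogeneous function $\Psi:N_{\mathbb R}\to\mathbb R$, then $H^2(X,\mathcal O(D_\psi))=0$.*

No compatibility between $\Psi$ and the cones of $\Sigma$ is assumed.

*Proof.* By (2.1) and Alexander duality, it suffices to show that $S^2\setminus V(m)$ is connected for every $m$. The set $K=\{m+\Psi<0\}$ is an open convex cone not containing $0$. Hence $S^2\setminus K$ is connected. Convexity also gives $V(m)\subset K$.

Let $y\in S^2\setminus V(m)$, and let $\tau$ be a cone containing $y$. Choose a linear form $\ell$ with $\ell(y)>0$ and $\ell\le0$ on $\tau_m$. Some generator $v$ of $\tau$ has $\ell(v)>0$. This $v$ is not negative, so $v\notin K$. The arc from $y$ to the direction of $v$ lies in $\tau\cap\{\ell>0\}$, and therefore misses $V(m)$. Thus $y$ is joined to $S^2\setminus K$ outside $V(m)$. ∎

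### 2.2. Winding numbers

Let $\psi$ be a support function on the fan of a complete toric surface. Its slopes on the maximal cones, taken in anticlockwise order, are the vertices of a closed polygon $\gamma_\psi$. Write $w_\psi(m)$ for the winding number of $\gamma_\psi$ around $m$. Gross and Matessi recover cohomology groups from such winding numbers at lattice points. We need only the classical integrated form.

**Lemma 2.2.** $D_\psi^2=2\int w_\psi(m)\,dm$.

*Proof.* Both sides are quadratic forms in $\psi$. For strictly convex $\psi$, both equal twice the area enclosed by $\gamma_\psi$. These $\psi$ form a nonempty open set. ∎

**Example 2.3.** Take the fan with rays $\pm e_1$, $\pm e_2$ and $e_1-e_2$. Put
$$d_j=\psi(e_j)+\psi(-e_j),\qquad t=\psi(e_1-e_2)-\psi(e_1)-\psi(-e_2).$$
Then $\gamma_\psi$ is the sum of a rectangle with signed sides $d_1,d_2$ and a right triangle with legs $|t|$ at one corner. The triangle is negatively wound for either sign of $t$. Thus
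$$D_\psi^2=2d_1d_2-t^2 .$$

## 3. Rank two bundles and resolutions

By a threefold we mean an integral separated scheme of finite type over $k$, of dimension three.

### 3.1. Gluing local extensions

**Definition 3.1.** A Weil divisor $D$ on a normal threefold $X$ is *admissible* if there is a finite set $P$ of closed points such that:

* (a) $\mathcal O(-D)$ is invertible on $X\setminus P$;
* (b) each $p\in P$ has an affine neighbourhood $U_p$ with two sections $f,g$ of $\mathcal O(-D)$ which generate it on $U_p\setminus\{p\}$.

We may assume that $P\subset\operatorname{Supp}D$ and that $U_p\cap P=\{p\}$.

**Proposition 3.2.** *Let $X$ be open in a normal threefold $\bar X$. Let $\bar D$ be an effective Weil divisor on $\bar X$ with $H^2(\bar X,\mathcal O(2\bar D))=0$, whose restriction $D$ to $X$ is admissible. Then there are a rank two vector bundle $E$ on $X$ with trivial determinant, and a map $s:E\to\mathcal O_X$ which is surjective exactly on $X\setminus\operatorname{Supp}D$.*

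*Proof.* Let $\mathcal L$ be the line bundle $\mathcal O(D)$ on $X\setminus P$. On $U_p\setminus\{p\}$ we have the Koszul sequence
$$0\to\mathcal L\to\mathcal O^{\oplus2}\xrightarrow{(f,g)}\mathcal L^{-1}\to0,$$
with class $\xi_p\in H^1(U_p\setminus\{p\},\mathcal O(2D))$. Since $U_p$ is affine, this group is the local cohomology group $H^2_p(\mathcal O(2\bar D))$. The exact sequence
$$H^1(\bar X\setminus P,\mathcal O(2\bar D))\to\bigoplus_{p\in P}H^2_p(\mathcal O(2\bar D))\to H^2(\bar X,\mathcal O(2\bar D))=0$$
provides a class restricting to every $\xi_p$. On $X\setminus P$ it defines an extension
$$0\to\mathcal L\to E^\circ\to\mathcal L^{-1}\to0 .$$

The bundle $E^\circ$ is free on each $U_p\setminus\{p\}$, so it extends to a vector bundle $E$ on $X$. By normality, the trivialization of $\det E^\circ$ and the map $E^\circ\to\mathcal L^{-1}\subset\mathcal O$ both extend over $P$. Call the extended map $s$. Its zero locus is closed and agrees with $\operatorname{Supp}D$ outside $P$. Since $P\subset\operatorname{Supp}D$, it equals $\operatorname{Supp}D$. ∎

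**Lemma 3.3.** *Suppose that $X$ is covered by affine open sets $U_\alpha$, each of which is the locus where a map $s_\alpha:E_\alpha\to\mathcal O_X$ from a vector bundle is surjective. Then every coherent sheaf $\mathcal F$ is a quotient of a finite direct sum of tensor powers of the $E_\alpha$.*

*Proof.* Let $I_\alpha$ be the image of $s_\alpha$. A section of $\mathcal F$ on $U_\alpha$ extends to a map $I_\alpha^n\to\mathcal F$ for some $n$ [St, Tag 01YB]. Compose this with the surjection $E_\alpha^{\otimes n}\to I_\alpha^n$. Now take the sum over a finite subcover and over generators of each $\mathcal F(U_\alpha)$. ∎

### 3.2. Toric threefolds

**Lemma 3.4.** *On a complete toric threefold, every divisor $D_\psi$ has an admissible positive multiple.*

*Proof.* Let $P$ be the set of fixed points. For a maximal cone $\sigma$, with fixed point $p$, the sections of $\mathcal O(-D_\psi)$ on $U_\sigma$ are spanned by the characters in the polyhedron
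$$\Delta=\{m\in M_{\mathbb R}:\langle m,v\rangle\ge\psi(v)\text{ for all generators }v\text{ of }\sigma\}.$$
Multiplying $\psi$ by a positive integer, we may assume that all these polyhedra have integral vertices.

The normal fan of $\Delta$ subdivides $\sigma$ without adding rays. It therefore comes from non-crossing diagonals of the polygon over which $\sigma$ is the cone. It defines a proper map $\pi:Y\to U_\sigma$ which is an isomorphism away from $p$. On $Y$ the sheaf $\mathcal O(-D_\psi)$ is invertible, and is generated by $\chi^m$ on the chart of a vertex $m$ of $\Delta$. This proves (a).

The vertices and bounded edges of $\Delta$ form a tree, dual to the subdivision of the polygon. The fibre $\pi^{-1}(p)$ is either a point or the union of the curves corresponding to these edges. Colour the vertices black and white so that adjacent vertices have different colours, and set
$$f=\sum_{m\text{ black}}\chi^m,\qquad g=\sum_{m\text{ white}}\chi^m .$$
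On the curve of an edge $[m,m']$, these restrict to $\chi^m$ and $\chi^{m'}$, which have no common zero. If $\Delta$ has only one vertex, one of $f,g$ is already a generator. Thus $f$ and $g$ have no common zero on $\pi^{-1}(p)$. By properness they have none over a neighbourhood of $p$, which proves (b). ∎

**Theorem 3.5.** *Every toric threefold $X$, over any field, has the resolution property. If $X$ is complete, then for each maximal cone $\sigma$ there is a rank two bundle $E_\sigma$ with trivial determinant and a map $E_\sigma\to\mathcal O_X$ which is surjective exactly on $U_\sigma$.*

*Proof.* Suppose first that $X$ is complete. Let $m_1,\dots,m_r\in M$ be inward normals to the facets of $\sigma$, and define
$$\Psi(y)=\sum_j\max\{0,-\langle m_j,y\rangle\}.$$
This function is convex, integral on $N$, zero on $\sigma$ and positive elsewhere. It defines an effective divisor with support $X\setminus U_\sigma$. By Lemma 3.4, some positive multiple $D$ of this divisor is admissible. Proposition 2.1 gives $H^2(X,\mathcal O(2D))=0$. Proposition 3.2 now produces $E_\sigma$, and Lemma 3.3 gives the resolution property.

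In general, $X$ is open in a complete toric threefold, since every fan can be completed [Su]. Coherent sheaves extend to the completion, so the resolution property passes to $X$. ∎

In particular, the threefolds of Fulton and of Payne have the resolution property.

### 3.3. Threefolds with klt singularities

Both ingredients have non-toric versions. The convex function is replaced by an ample divisor on a projective modification, and the polyhedron $\Delta$ by a divisorial algebra.

**Theorem 3.6.** *Let $X$ be a normal threefold over an algebraically closed field. Suppose that $\bigoplus_{n\ge0}\mathcal O_X(-nD)$ is a finitely generated $\mathcal O_X$-algebra for every Weil divisor $D$. Then $X$ has the resolution property. In particular, this holds in characteristic zero if $X$ is locally klt for some boundary.*

*Proof.* The finite generation in the klt case is a consequence of [BCHM]; see [Ko, Exercise 90].

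Fix a closed point $x$ and an affine neighbourhood $U$. Let $\bar X$ be a normal compactification of $X$. By Chow's lemma [Co, Corollary 2.6], there is a projective variety $Z$ with a birational morphism $\rho:Z\to\bar X$ which is an isomorphism over $U$. As $\bar X$ is normal, $\rho$ is an isomorphism over the complement of a closed set of dimension at most one.

Choose an effective ample divisor $H$ on $Z$ which contains $Z\setminus U$ and misses $x$. Put $\bar D=\rho_*H$ and $D=\bar D|_X$. The open set $Z\setminus H\subset U$ is affine, so its complement in $\bar X$ has pure codimension one. That complement is therefore $\operatorname{Supp}\bar D$. Thus $X\setminus\operatorname{Supp}D$ is an affine neighbourhood of $x$.

For $n\gg0$, Serre vanishing, in its relative and absolute forms, gives
$$H^2(\bar X,\rho_*\mathcal O(nH))=H^2(Z,\mathcal O(nH))=0 .$$
The inclusion $\rho_*\mathcal O(nH)\subset\mathcal O(n\bar D)$ has cokernel supported in dimension at most one. Hence $H^2(\bar X,\mathcal O(n\bar D))=0$.

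By finite generation and [KM, Lemma 6.2], there is a small projective birational map $\pi:Y\to X$ on which the strict transform $-D_Y$ is $\mathbb Q$-Cartier and $\pi$-ample. The exceptional locus has dimension at most one. So $\pi$ is an isomorphism outside a finite set $P\subset X$, and its fibres have dimension at most one.

For $n$ sufficiently large and divisible, $\mathcal O_Y(-nD_Y)$ is invertible and relatively generated. Over an affine neighbourhood of $p\in P$, two general sections of it have no common zero on $\pi^{-1}(p)$. By properness they have none over a smaller neighbourhood. Thus $nD$ is admissible. Apply Proposition 3.2 to $n\bar D$, let $x$ vary, and use Lemma 3.3. ∎

**Remark 3.7.** By [To, Theorem 1.1], each of these threefolds is the quotient of a quasi-affine scheme by a free action of some $\mathrm{GL}_r$. When $X$ is complete, the rank two bundles we have constructed are nontrivial, because a map $\mathcal O_X^{\oplus2}\to\mathcal O_X$ is either zero or surjective.

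## 4. An inequality for Chern classes

From now on $k=\mathbb C$. Let $e_0,e_1,e_2$ be a basis of $N$, with coordinates $x_0,x_1,x_2$ and indices taken modulo $3$. For a rational number $\epsilon\geq0$, put
$$w_i=e_{i+1}-e_{i+2},\qquad a_i=e_i+\epsilon w_i,\qquad b_i=-e_i+\epsilon w_i .$$
For $\epsilon>0$, we call a complete fan *$\epsilon$-twisted* if, for each $i$, the vectors $a_i$ and $b_i$ lie in a common cone. The cyclic arrangement is modelled on Oda's non-projective threefold [Od, §2.3].

### 4.1. Choice of polarization

Let $\Theta$ be a projective simplicial fan having the nine vectors $a_i,b_i,w_i$ on its rays. For a support function $\psi$ on $\Theta$, define
$$R(\psi)=\sum_i\big(\psi(a_i)+\psi(b_i)-2\epsilon\,\psi(w_i)\big).$$
This vanishes on linear functions, so it depends only on the class of $\psi$. For a divisor class $A$, consider the quadratic form
$$Q_A(\xi)=\xi^2\cdot A-\tfrac12(\xi\cdot A^2)\,R(\xi)$$
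on $N^1(X_\Theta)_{\mathbb R}$. We call a rational class $A$ *good* if it is ample and $Q_A$ is negative definite.

**Lemma 4.1.** *For all sufficiently small $\epsilon$, there is such a fan $\Theta_\epsilon$ with a good class.*

*Proof.* Let $\Theta_0$ be the fan of $(\mathbb P^1)^3$ subdivided at the three vectors $w_i$. It describes the blow-up of three disjoint lines. Let $\Theta_\epsilon$ be obtained by moving $e_i$ to $a_i$ and $-e_i$ to $b_i$, keeping the combinatorial type. We identify each $N^1$ with the space of functions on the nine vectors which vanish at the $b_i$.

First let $\epsilon=0$. We use the coordinates
$$d_i=\psi(e_i)+\psi(-e_i),\qquad t_i=\psi(w_i)-\psi(e_{i+1})-\psi(-e_{i+2}).$$
The pull-back of $\mathcal O(1,1,1)$ is $H=S_0+S_1+S_2$, where $S_j$ is a general fibre of the $j$-th projection. The fan of $S_j$ is the part of $\Theta_0$ in the plane $x_j=0$, which is the fan of Example 2.3. Hence
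$$\psi^2\cdot H=2\sum_{i<j}d_id_j-\sum_i t_i^2,\qquad\psi\cdot H^2=2\sum_i d_i,\qquad R(\psi)=\sum_i d_i .$$
Therefore
$$Q_H(\psi)=-\sum_i d_i^2-\sum_i t_i^2 .$$
Since $H$ is nef, every rational ample class close to $H$ is good.

A class which is ample for $\epsilon=0$ remains ample for small $\epsilon$. Its cube is six times the volume of its polytope, and so is continuous in $\epsilon$. It follows that the intersection form is continuous in $\epsilon$, and so is $R$. A good class thus remains good. ∎

**Lemma 4.2.** *If $\Theta$ has a good class, so does every star subdivision of $\Theta$ at a new ray.*

*Proof.* Let $G$ be the exceptional divisor and $A$ the pull-back of a good class. Then $A_\lambda=A-\lambda G$ is ample for small rational $\lambda>0$. We have $R(G)=0$. The new $N^1$ is spanned by $G$ and the pulled-back classes $\xi$.

If $G$ maps to a curve, then $G\cdot\xi\cdot\xi'=0$ for pulled-back classes $\xi,\xi'$, and $G^2\cdot A<0$. As $\lambda\to0$, the form $Q_{A_\lambda}$ tends to the orthogonal sum of the old form and the negative number $G^2\cdot A$.

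If $G$ maps to a point, then $G\cdot\xi\equiv0$ and $G^3>0$, so
$$Q_{A_\lambda}(\xi+cG)=Q_A(\xi)-\lambda G^3c^2-\tfrac12\lambda^2G^3\,c\,R(\xi).$$

In both cases the form is negative definite for small $\lambda$. ∎

Now fix a small $\epsilon>0$ and an $\epsilon$-twisted fan $\Sigma$, with variety $X$. We can pass from $\Theta_\epsilon$ to a smooth refinement of $\Sigma$ by star subdivisions. First, for each plane spanned by a wall of $\Sigma$, subdivide the two-dimensional cones which cross that plane. Then resolve the singularities as in [CLS, Theorem 11.1.9]. We obtain a smooth projective toric threefold $Z$, a toric birational morphism $\rho:Z\to X$, and a good class $A$ on $Z$.

### 4.2. Support functions of subsheaves

**Lemma 4.3.** *Let $E$ be a vector bundle on $X$, not necessarily toric, and let $F\subset\rho^*E$ be a saturated subsheaf. Then $R(c_1(F))\le0$, with equality if $F=\rho^*E$.*

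*Proof.* Let $r$ be the rank of $F$, and choose a generator $s$ of $\det F$ over $T$. Then $c_1(F)=D_\psi$, where $\psi(v)$ is the order of $s$ along $D_v$. Since $F$ is a subbundle in codimension one, this is also the order of $s$ as a rational section of $\rho^*\bigwedge^rE$.

Let $\sigma\in\Sigma$ contain $a_i$ and $b_i$. On $U_\sigma$, write $\bigwedge^rE$ as a direct summand of a free module. Then $s$ becomes a tuple of Laurent polynomials. If $S\subset M$ is the set of their exponents, we have
$$\psi(v)=\min_{m\in S}\langle m,v\rangle$$
on every ray of the fan of $Z$ contained in $\sigma$. The right-hand side is concave and homogeneous, and $a_i+b_i=2\epsilon w_i$. Hence $\psi(a_i)+\psi(b_i)\le2\epsilon\,\psi(w_i)$.

If $F=\rho^*E$, then $\det E$ is trivial on $U_\sigma$, so $\psi$ is linear on $\sigma$ and equality holds. ∎

### 4.3. The inequality

We use two results about an $A$-semistable torsion-free sheaf $\mathcal G$ on $Z$, where semistability is with respect to slope. Bogomolov's inequality [HL, Theorem 7.3.1] states that
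$$2\operatorname{ch}_2(\mathcal G)\cdot A\le\frac{c_1(\mathcal G)^2\cdot A}{\operatorname{rk}\mathcal G}.$$
Simpson's theorem [Si, Corollary 3.10 and the following remark] states that if $\mathcal G$ is locally free and $c_1(\mathcal G)\cdot A^2=\operatorname{ch}_2(\mathcal G)\cdot A=0$, then $\mathcal G$ is an iterated extension of unitary flat bundles.

**Theorem 4.4.** *Every vector bundle $E$ on $X$ satisfies $\operatorname{ch}_2(\rho^*E)\cdot A\le0$. Equality holds only if $E$ is trivial.*

*Proof.* Let $0=F_0\subset\dots\subset F_l=\rho^*E$ be the Harder–Narasimhan filtration. Write $r_j$ for the rank of $F_j/F_{j-1}$, and put
$$\xi_j=c_1(F_j/F_{j-1})/r_j,\qquad\mu_j=\xi_j\cdot A^2 .$$
Thus $\mu_1>\dots>\mu_l$. Summation by parts and Lemma 4.3 give
$$\sum_j r_j\mu_jR(\xi_j)=\sum_{j<l}(\mu_j-\mu_{j+1})\,R(c_1(F_j))\le0 .$$
Applying Bogomolov's inequality to each quotient, we obtain
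$$2\operatorname{ch}_2(\rho^*E)\cdot A\le\sum_jr_j\,\xi_j^2\cdot A\le\sum_jr_j\,Q_A(\xi_j)\le0 .$$

If equality holds, then every $\xi_j$ vanishes, because $Q_A$ is negative definite. Hence $l=1$ and $c_1(\rho^*E)=0$, and Simpson's theorem applies. As $Z$ is simply connected and $H^1(Z,\mathcal O_Z)=0$, the bundle $\rho^*E$ is trivial. So is $E=\rho_*\rho^*E$. ∎

## 5. A threefold without toric vector bundles

We now construct an $\epsilon$-twisted fan which has no piecewise quadratic functions other than polynomials. We begin with a subdivision that is not face-to-face, where the computation is short, and then move it into a fan.

### 5.1. Eight cones

Fix a rational $\epsilon>0$ small enough for Section 4, and put $g_i=x_{i+1}-x_{i+2}-\epsilon x_i$. These three forms are linearly independent. Define
$$u_i=-e_i,\qquad p_i=e_i+\epsilon e_{i+1},\qquad q_i=e_i-\epsilon e_{i+2},$$
and define $z_i$ by $g_i=g_{i+2}=0$ and $g_{i+1}=-1$. For small $\epsilon$, the direction of $z_i$ is close to that of $(1,1,1)$. Consider the simplicial cones
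$$\begin{aligned}
\Omega_-&=\{x_0,x_1,x_2\le0\}&&=\langle u_0,u_1,u_2\rangle,\\
\Lambda_i&=\{x_{i+1}\ge0,\ x_{i+2}\le0,\ g_i\ge0\}&&=\langle u_i,p_i,q_i\rangle,\\
K_i&=\{x_{i+1}\ge0,\ g_i\le0,\ g_{i+2}\ge0\}&&=\langle q_i,z_i,p_{i+2}\rangle,\\
\Omega_+&=\{g_0,g_1,g_2\le0\}&&=\langle z_0,z_1,z_2\rangle .
\end{aligned}$$
The vectors $a_i$ and $b_i$ lie in the interior of $\Lambda_i$.

On $S^2$, the sides of these cones lie along six arcs of great circles. Each arc contains four of our twelve vectors, and hence three edges. The order of the vectors is found by evaluating the forms $x_j$ and $g_j$.

| Plane | Vectors, in order | Cones adjacent along the three edges |
|---|---|---|
| $x_{i+2}=0$ | $p_i,\ q_{i+1},\ u_i,\ u_{i+1}$ | $(\Lambda_i,K_{i+1})$, $(\Lambda_i,\Lambda_{i+1})$, $(\Omega_-,\Lambda_{i+1})$ |
| $g_i=0$ | $q_i,\ p_i,\ z_i,\ z_{i+1}$ | $(\Lambda_i,K_i)$, $(K_i,K_{i+1})$, $(\Omega_+,K_{i+1})$ |

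The eight cones tile $N_{\mathbb R}$. To see this, note that the positive octant, $\Omega_-$ and the three wedges $\{x_{i+1}\ge0\ge x_{i+2}\}$ form a tiling. Removing $\Omega_-$ and the $\Lambda_i$ leaves the positive octant with the three cones $\langle e_i,p_i,q_i\rangle$ attached. In the plane $x_0+x_1+x_2=1$, this is the region bounded by the hexagon $q_0p_0q_1p_1q_2p_2$.

The cones $K_i$ and $\Omega_+$ have disjoint interiors, as the signs of the $g_j$ show. By the table, their union is bounded by the same hexagon. So they fill the remaining region.

### 5.2. Piecewise quadratic functions

Call a collection of quadratic forms $(P_C)$, indexed by the eight cones, *compatible* if any two adjacent forms agree on the plane spanned by their common edge.

**Lemma 5.1.** *In a compatible collection, all eight forms are equal.*

*Proof.* Subtracting a fixed form, we may assume that $P_{\Omega_-}=0$. The first row of the table shows that $P_{\Lambda_i}$ and $P_{\Lambda_{i+1}}$ both vanish on $x_{i+2}=0$. Hence
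$$P_{\Lambda_i}=\alpha_i\,x_{i+1}x_{i+2}$$
for some constants $\alpha_i$.

Let $P=P_{\Omega_+}$. The second row shows that $P$, $P_{K_{i+1}}$, $P_{K_i}$ and $P_{\Lambda_i}$ agree on $g_i=0$. In particular, $P$ vanishes at all six vectors $p_i,q_i$.

On the plane $x_{i+2}=0$, write $P=c_ix_i^2+\beta_ix_ix_{i+1}+c_{i+1}x_{i+1}^2$. Evaluating at $p_i$ and $q_{i+1}$ gives
$$c_i+\epsilon\beta_i+\epsilon^2c_{i+1}=0,\qquad\epsilon^2c_i-\epsilon\beta_i+c_{i+1}=0 .$$
Adding these, we find $c_{i+1}=-c_i$ for every $i$ modulo $3$. So all the $c_i$ vanish, and then so do the $\beta_i$. Thus $P=0$.

Since $g_i$ does not divide $x_{i+1}x_{i+2}$, it follows that $\alpha_i=0$. Finally, $P_{K_i}$ vanishes on the three planes bounding $K_i$, so it is zero. ∎

**Proposition 5.2.** *There is an $\epsilon$-twisted complete rational fan $\Sigma$, with twelve rays, on which every continuous function given by a quadratic form on each cone is a single quadratic form.*

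*Proof.* We move the twelve vectors slightly, keeping the same eighteen edges. Compatibility is a linear system whose coefficients depend continuously on the vectors, and its rank cannot drop under a small motion. So Lemma 5.1 continues to hold. The vectors $a_i,b_i$ also remain inside the cell coming from $\Lambda_i$. It remains to choose the motion so that all cells become strictly convex spherical polygons.

Consider one of the six arcs, with vectors $y_0,y_1,y_2,y_3$. By the table, one cell has $y_0y_1y_2$ as a side, with a flat angle at $y_1$. Another has $y_1y_2y_3$ as a side, with a flat angle at $y_2$. Apart from these twelve flat angles, all angles are less than $\pi$.

Each of the twelve vectors is an inner point of exactly one arc, and an endpoint of exactly one other. Move it within the plane of the first arc and off the plane of the second. Choose the direction so that it moves to the side of the cell having a flat angle at its neighbour on the second arc.

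On each arc, $y_1$ and $y_2$ then stay in the original plane, while $y_0$ and $y_3$ leave it on the chosen sides. Both flat angles become less than $\pi$. For a small rational motion we obtain a complete fan, whose maximal cones are the cones over two triangles and six pentagons. ∎

### 5.3. Conclusion

**Theorem 5.3.** *Let $X$ be the complete complex toric threefold of the fan in Proposition 5.2. Every toric vector bundle on $X$ is equivariantly isomorphic to $\mathcal O_X\otimes V$ for a representation $V$ of $T$. Consequently $X$ has the resolution property, but the stack $[X/T]$ does not.*

*Proof.* Let $E$ be a toric vector bundle. On each maximal chart $U_\sigma$ it splits equivariantly, with characters $m_{\sigma,1},\dots,m_{\sigma,r}\in M$. On a common face of two cones, the two lists have the same restrictions up to order. Hence the forms
$$P_\sigma=\sum_jm_{\sigma,j}^2$$
define a continuous piecewise quadratic function. By Proposition 5.2, they all equal one form $P$.

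Let $\rho:Z\to X$ and $A$ be as in Section 4. The equivariant class $\operatorname{ch}_2^T(\rho^*E)$ restricts to $P/2$ at every fixed point of $Z$. Restriction to the fixed points is injective on the rational equivariant cohomology of $Z$. So this class is pulled back from the classifying space of $T$, and its image $\operatorname{ch}_2(\rho^*E)$ in ordinary cohomology is zero.

By Theorem 4.4, $E$ is trivial as a vector bundle. The evaluation map $\mathcal O_X\otimes H^0(X,E)\to E$ is therefore an equivariant isomorphism.

The ideal sheaf of a fixed point is equivariant and has no nonzero global sections, so it is not a quotient of such a bundle. Thus $[X/T]$ does not have the resolution property, whereas $X$ has it by Theorem 3.5. ∎

## References

[AGP] D. Anderson, R. Gonzales and S. Payne, *Equivariant Grothendieck–Riemann–Roch and localization in operational K-theory*, Algebra Number Theory 15 (2021).

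[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[CLS] D. Cox, J. Little and H. Schenck, *Toric varieties*, Amer. Math. Soc., 2011.

[Co] B. Conrad, *Deligne's notes on Nagata compactifications*, J. Ramanujan Math. Soc. 22 (2007).

[Cr] S. Cristancho, *Toric vector bundles with trivial Chern class and flag decorations*, arXiv:2609.17898.

[GK] S. Gharib and K. Karu, *Vector bundles on toric varieties*, arXiv:1110.0030.

[GM] M. Gross and D. Matessi, *On homological mirror symmetry of toric Calabi-Yau threefolds*, arXiv:1503.03816.

[Gr] P. Gross, *The resolution property of algebraic surfaces*, Compos. Math. 148 (2012).

[HL] D. Huybrechts and M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge Univ. Press, 2010.

[KM] J. Kollár and S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

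[Ko] J. Kollár, *Exercises in the birational geometry of algebraic varieties*, arXiv:0809.2579.

[KP] E. Katz and S. Payne, *Piecewise polynomials, Minkowski weights, and localization on toric varieties*, Algebra Number Theory 2 (2008).

[MS] S. Mathur and S. Schröer, *The resolution property holds away from codimension three*, arXiv:2109.09623.

[Od] T. Oda, *Convex bodies and algebraic geometry*, Springer, 1988.

[Pa] S. Payne, *Toric vector bundles, branched covers of fans, and the resolution property*, J. Algebraic Geom. 18 (2009).

[PS] M. Perling and S. Schröer, *Vector bundles on proper toric 3-folds and certain other schemes*, Trans. Amer. Math. Soc. 369 (2017).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[St] The Stacks Project.

[Su] H. Sumihiro, *Equivariant completion*, J. Math. Kyoto Univ. 14 (1974).

[SV] S. Schröer and G. Vezzosi, *Existence of vector bundles and global resolutions for singular surfaces*, Compos. Math. 140 (2004).

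[To] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004).
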